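# The exact multiplier in Steenrod's realization problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that ⌊(n−1)/2⌋! times any n-dimensional integral homology class is the image of the fundamental class of a closed stably complex manifold. With Rozhdestvenskii's lower bound, this determines the optimal multiplier in Steenrod's problem in every dimension, for both oriented and stably complex manifolds. A short, separate argument shows that the Antieau–Williams bound in the topological period–index problem is sharp for all periods and dimensions.

## 1. Introduction

Steenrod asked whether every class in $H_n(X;\mathbb Z)$ is the image of the fundamental class of a closed oriented smooth manifold. Thom [T] showed that the answer is no, but that a multiple depending only on $n$ is always realizable. Let $k_{SO}(n)$ be the least positive multiplier that works for all spaces and all $n$-dimensional classes. Define $k_U(n)$ in the same way using stably complex manifolds.

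Brumfiel and Buchstaber gave upper bounds in 1969, and Brumfiel asked for the exact value of $k_{SO}(n)$; see [R] for the history. By results of Novikov and Brown–Peterson, $k_{SO}(n)$ is the odd part of $k_U(n)$. The best previous bounds I know are those of Rozhdestvenskii [R, Theorem 1]:

$$\Big\lfloor \frac{n-1}{2}\Big\rfloor!\ \ \Big|\ \ k_U(n)\ \ \Big|\ \ \prod_p p^{\lfloor (n-3)/(2p-2)\rfloor}\qquad(n\ge3). \tag{1.1}$$

He showed that the lower bound is exact for $k_U$ when $n<12$, and that its odd part is exact for $k_{SO}$ when $n<24$. The value $k_{SO}(24)$ was left open.

**Theorem A.** For every $n\ge1$,
$$k_U(n)=\Big\lfloor \frac{n-1}{2}\Big\rfloor!,$$
and $k_{SO}(n)$ is the odd part of this number.

The new part is the upper bound. For example, $k_{SO}(24)=155925$.

The second result concerns Brauer classes. Let $X$ be a finite complex and $\alpha\in H^3(X;\mathbb Z)$ a class of finite order $n$. Its index is the greatest common divisor of the $N$ for which $\alpha$ is the class of a principal $PU_N$-bundle. Antieau and Williams [AW2, Theorem A] proved that if $\dim X\le 2d$, then

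$$\operatorname{ind}(\alpha)\ \Big|\ n^{d-1}\prod_{p\mid n}p^{\operatorname{ord}_p((d-1)!)}. \tag{1.2}$$

Sharpness was known for $d\le3$ [AW1], and for $d=4$ with $4\nmid n$ [Gu1]. Crowley and Gu [CG] recently proved it when the least prime $p$ dividing $n$ is odd and $d\le p+1$.

**Theorem B.** For all $n,d\ge2$, equality holds in (1.2) for a generator of $H^3$ of a finite $2d$-skeleton of $K(\mathbb Z/n,2)$.

For $d=4$ and $4\mid n$ this contradicts the value stated in [Gu2]. Section 7 includes a separate check of the first such case.

**Method.** Davis and Wilson [DW] determine the Adams spectral sequence for $k(1)_*K(\mathbb Z/2,2)$ by forcing its differentials. They separate the $v_1$-towers from the classes in filtration zero. They obtain a relation from a null composite, using $\mathbb{CP}^\infty\to K(\mathbb Z/2,2)$. They then run an induction in which higher differentials force lower ones.

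Our proof of Theorem A has a similar pattern, in a Bockstein spectral sequence. A null composite gives a relation
$$(\text{first Bockstein of }c)+(\text{higher Bocksteins})=0,\qquad |c|=2m.$$
The higher Bocksteins come from classes of degree at most $2m/p$. An analysis of $v_1$-towers shows by induction that they vanish. The first Bockstein is then forced to vanish, and this gives Theorem A in dimension $2m$. For Theorem B, the test map from projective space forces all the relevant differentials at once.

The use of Pontryagin duality to turn surjectivity into a splitting problem goes back to Brown and Gitler [BG]. A related duality is used in [R].

## 2. Conventions and quoted results

In §§2–6 we fix a prime $p$, possibly $2$, and work $p$-locally. Put
$$R=\mathbb Z_{(p)},\qquad q=2p-2,\qquad \nu(i)=\operatorname{ord}_p(i!).$$
Coefficients are $\mathbb F_p$ unless shown. Homology is reduced, except when it is regarded as an algebra. A mod $p$ class is *integral* if it lifts to $R$-coefficients.

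We write $\tilde\beta$ for a Bockstein with values in $R$-cohomology, $D$ for Spanier–Whitehead duality, $\Omega_0^\infty$ for the base component of $\Omega^\infty$, and $\ell$ for the length of an $R$-module. For $p=2$, read $\beta^\epsilon P^t$ as $Sq^{2t+\epsilon}$.

We use the following published results.

**(F1) Brown–Gitler spectra** [GLM, Go]. For $i\ge1$ there is a finite $p$-torsion spectrum $B(i)$, indexed by $2i$ in [Go], with
$$H^*B(i)=A/A\{\chi(\beta^\epsilon P^t):pt+\epsilon>i\}.$$
There is a natural isomorphism $B(i)_{2i}(E)\cong \mathcal D_{2i}H_*(\Omega_0^\infty E)$ for spectra $E$.

Here $\mathcal D_*H$ is the Dieudonné module of a connected bicommutative Hopf algebra $H$. There is a natural injection $P_{2i}H\to\mathcal D_{2i}H$ from the primitives, and a natural surjection $\mathcal D_{2i}H\to Q_{2i}H$ to the indecomposables. If $H$ is a free graded-commutative algebra of finite type, then $\ell(\mathcal D_{2i}H)=\sum\dim Q_aH$. The sum is over the $a$ with $2i=ap^l$ for some $l\ge0$, with $a$ even if $p$ is odd.

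**(F2) Homology of $QX$** [CLM, Part I]. For connected $X$, the algebra $H_*(\Omega^\infty\Sigma^\infty X)$ is free graded-commutative. The degrees of its generators depend only on the graded vector space $H_*X$.

**(F3) Integral Brown–Gitler spectra** [GJM]; see also [Sh, CDGM]. For $k\ge0$ there is a finite $p$-local spectrum $B_1(k)$ with $\pi_0=R$, finite higher homotopy groups, and
$$H^*B_1(k)=A/A\{\beta,\ \chi P^t:t>k\}.$$
For every CW complex $X$, the map $B_1(k)_nX\to H_n(X;R)$ is onto for $n\le2p(k+1)-1$.

The references use a $p$-complete spectrum. It is obtained by attaching a finite torsion spectrum to $S^\wedge_p$. The attaching map lifts to $S_{(p)}$, which gives our model. Surjectivity for finite $X$, and hence for all $X$, descends by faithful flatness.

**(F4) Suspension** [Br2, §5], [K, §29]. If $X$ is a connected infinite loop space of finite type, then homology suspension $H_*X\to H_{*+1}BX$ takes values in the primitives and is injective on primitives of odd degree.

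**(F5) Bocksteins** [Br1, §5], [M, §10]. Let $U$ be a finite product of spaces $K(\mathbb F_p,a)$ with $a\ge1$. There is a set of classes $b$ of positive even degree such that, for $r\ge2$, the cohomology Bockstein spectral sequence has
$$E_r=\mathbb F_p[b^{p^{r-1}}]\otimes\Lambda[\beta_r(b^{p^{r-1}})].$$

We also use the iterated Pontryagin powers [Th], which are natural operations
$$\mathcal P^l:H^{2t}(X;\mathbb F_p)\to H^{2tp^l}(X;\mathbb Z/p^{l+1}).$$
The class $\mathcal P^la$ reduces mod $p$ to $a^{p^l}$. If $a$ has an integral lift $x$, then $\mathcal P^la$ is the reduction of $x^{p^l}$, so $\tilde\beta\mathcal P^la=0$.

**(F6) Modules over $\Lambda[Q_0,Q_1]$** [A, Part III, §16]. A finite graded module is a direct sum of a free module and zigzags, also called lightning flashes. A zigzag has a basis arranged along a path. The edges of the path alternate between $Q_0$ and $Q_1$ and alternate in direction. Each zigzag contributes exactly $2$ to the total dimension of $Q_0$-homology and $Q_1$-homology.

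### The homology of Brown–Gitler spectra

We recall the standard dual description of the modules in (F1) and (F3). Let $\xi_n,\tau_n$ be the conjugate Milnor generators, of degrees $2p^n-2$ and $2p^n-1$, and give both weight $p^n$. Treat $\xi_0$ as a variable of degree $0$ and weight $1$. At $p=2$, use $\xi_n=\zeta_n^2$ for $n\ge1$ and $\tau_n=\zeta_{n+1}$; the description is then additive.

Let $M(i)$ be the weight $i$ part of $\mathbb F_p[\xi_0,\xi_1,\dots]\otimes\Lambda[\tau_0,\tau_1,\dots]$. Let $M_1(i)\subset M(i)$ be spanned by the monomials without $\tau_0$. Setting $\xi_0=1$ gives identifications inside $H_*H\mathbb F_p$:
$$H_*B(i)=M(i),\qquad H_*B_1(\lfloor i/p\rfloor)=M_1(i).$$
Up to sign, $Q_r$ acts as the derivation that sends $\tau_n$ to $\xi_{n-r}^{p^r}$ for $n\ge r$ and kills the other generators. So there is an exact sequence of modules over the $Q_r$,
$$0\to M_1(i)\to M(i)\to\Sigma M_1(i-1)\to0. \tag{2.1}$$

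There is exactly one $\xi$-monomial $\mu_i$ of weight $i$ with all exponents less than $p$. By Legendre's formula it has degree $q\nu(i)$. The $Q_0$- and $Q_1$-complexes are Koszul complexes, and their homologies have the following bases.

| Module | $Q_0$-homology | $Q_1$-homology |
|---|---|---|
| $M_1(i)$, $i\ge0$ | $\xi_0^i$ | $\mu_i$ |
| $M(i)$, $i\ge1$ | none | $\mu_i,\ \tau_0\mu_{i-1}$ |

## 3. Realization as a splitting problem

Let $I$ denote Brown–Comenetz duality, so that $[E,IZ]=\operatorname{Hom}(\pi_0(E\wedge Z),\mathbb Q/R)$. Let $I_R$ denote Anderson duality. There is a natural map $\Sigma^{-1}IZ\to I_RZ$, which is an equivalence when $Z$ has finite homotopy groups. Define
$$Y_n(Z)=\Omega_0^\infty\Sigma^nI_RZ.$$
This is contravariant in $Z$, and $Y_{n+1}(\Sigma Z)=Y_n(Z)$. For $a\ge1$ there is an exact sequence
$$0\to\operatorname{Ext}_R(\pi_{n-a-1}Z,R)\to\pi_aY_n(Z)\to\operatorname{Hom}_R(\pi_{n-a}Z,R)\to0. \tag{3.1}$$

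**Lemma 3.1.** Let $Z$ be connective and of finite type, with $\pi_0Z=R$, and let $n\ge2$. Consider the statements:

- (a) Some class in $H^n(Y_n(Z);R)$ takes a unit value on a generator of $\pi_nY_n(Z)=R$.
- (b) The map $Z_nX\to H_n(X;R)$ is onto for every connected CW complex $X$.

Then (a) implies (b). The converse holds if the higher homotopy groups of $Z$ are finite.

*Proof.* Write $\bar Z\to Z\to HR\xrightarrow{\delta}\Sigma\bar Z$ for the Postnikov cofibre sequence. Its dual gives a principal fibration
$$K(R,n)\to Y_n(Z)\to Y_n(\bar Z).$$
Statement (a) says that its $k$-invariant $\kappa$ is zero.

Put $F=\Omega_0^\infty\Sigma^{n-1}I\bar Z$, and let $u\in H^n(F;\mathbb Q/R)$ be the class given by $I\delta$. For connected $X$, a based homotopy class $X\to F$ is the same as a homomorphism $h:\bar Z_{n-1}X\to\mathbb Q/R$. It pulls $u$ back to $h\delta_*:H_n(X;R)\to\mathbb Q/R$. Such homomorphisms $h$ separate elements, so (b) is equivalent to $u=0$.

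The natural map $F\to Y_n(\bar Z)$ pulls $\kappa$ back to the Bockstein of $u$, up to sign. The homotopy groups of $F$ are torsion, so $F$ is rationally acyclic and this Bockstein is injective. Thus (a) implies (b). If $\bar Z$ has finite homotopy groups, then $F\to Y_n(\bar Z)$ is an equivalence, and the converse follows. ∎

## 4. Consequences of the Dieudonné description

Put
$$T_i=\Sigma^{2i}DB(i),\qquad U_i=Y_{2i+1}(B(i))=\Omega_0^\infty\Sigma^{2i}IB(i).$$
The spectrum $T_i$ has cells in dimensions between $1$ and $2i$, and $B(i)_{2i}E=[T_i,E]$. The top homotopy group of $U_i$ is $\pi_{2i}U_i=\mathbb F_p$. Since $H^*B(i)$ is finite and cyclic, a self-map of $B(i)$ that is nonzero on $\pi_0=\mathbb F_p$ is an equivalence.

For a bounded-below spectrum $X$ of finite type, the Atiyah–Hirzebruch spectral sequence gives
$$\ell(B(i)_nX)\le\sum_a\dim H_aX\cdot\ell(\pi_{n-a}B(i)). \tag{4.1}$$
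Call $X$ *full* if equality holds for all $i\ge1$ and all $n\le2i$.

**Lemma 4.1.**

1. The suspension spectrum of a connected space of finite type is full, and so are its retracts.
2. If $X/p$ is full, then $X$ is full.
3. If $X$ is full, then $B(i)_nX\to H_nX$ is onto for $n\le2i+1$.
4. $T_i$ is a retract of the suspension spectrum of a connected space of finite type.

*Proof.* (1) Apply (F1) and (F2) to $\Sigma^{2i-n}X$. They show that the left side of (4.1) depends only on the graded vector space $H_*X$. Equality holds for wedges of spheres, so it holds for $X$. Both sides of (4.1) are additive in wedges, so equality passes to retracts.

(2) The right side for $X/p$ in degree $n$ is the sum of the right sides for $X$ in degrees $n$ and $n-1$. The left side for $X/p$ is at most the corresponding sum of left sides. So equality for $X/p$ forces equality for $X$.

(3) Equality in degree $n-1$ implies that no Atiyah–Hirzebruch differential enters that total degree. So the edge map in degree $n$ is onto.

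(4) This is well known; we include the argument. The natural map
$$[T_i,E]\cong\mathcal D_{2i}H_*(\Omega_0^\infty E)\to Q_{2i}H_*(\Omega_0^\infty E)\to H_{2i}E$$
is nonzero for $E=\Sigma^{2i}H\mathbb F_p$. By naturality it is nonzero on the identity of $T_i$. So the top class of $T_i$ comes from $H_{2i}(\Omega_0^\infty T_i)$. By (1) and (3), there is a map $T_i\to\Sigma^\infty\Omega_0^\infty T_i$ whose composite back to $T_i$ is nonzero on the top class. This composite is an equivalence. ∎

**Lemma 4.2.** Let $m\ge1$ and $k=\lfloor m/p\rfloor$. There is a cofibre sequence
$$\Sigma^{-1}B(m)\xrightarrow{\partial}C_m\to B_1(k)\xrightarrow{\rho}B(m) \tag{4.2}$$
in which $\rho$ is onto on $\pi_0$. Here $C_m$ is finite and connective, $\pi_0C_m=R$, and $H_*C_m\cong M_1(m-1)$ as a module over the $Q_r$.

*Proof.* We first show that $B_1(k)/p\simeq B(pk+1)$. Apply (F3) in degree $2pk+3\le2p(k+1)-1$ to $X\wedge(S^1\cup_pe^2)$. It shows that $(B_1(k)/p)_{2pk+2}X\to H_{2pk+2}X$ is onto for spaces $X$. By Lemma 4.1(4), the same holds for $X=T_{pk+1}$.

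A lift of the top class is a map $B(pk+1)\to B_1(k)/p$ over $H\mathbb F_p$. It is injective on homology. The two homologies have equal dimension by (2.1), so it is an equivalence.

Now put $X=\Sigma^{2m+1}DB_1(k)$. Then $X/p\simeq\Sigma^{2m-2pk}T_{pk+1}$, which is full. Hence $X$ is full, and its top mod $p$ class lifts to
$$B(m)_{2m+1}X=[B_1(k),B(m)].$$
Take $\rho$ to be such a lift. On homology it induces the inclusion in (2.1), and the assertions about $C_m$ follow. ∎

The next splitting is of the kind found in [BG].

**Lemma 4.3.** $U_m$ is a finite product of spaces $K(\mathbb F_p,a)$.

*Proof.* It suffices to show that the Hurewicz map $\pi_aU_m\to H_a(U_m;\mathbb F_p)$ is injective for every $a\ge1$. Suitable cohomology classes then give an equivalence to such a product.

Suppose $\alpha:S^a\to U_m$ is zero on mod $p$ homology, and let $X=U_m\cup_\alpha e^{a+1}$. Fullness gives
$$\ell(B(m)_{2m}X)=\ell(B(m)_{2m}U_m)+\ell(B(m)_{2m}S^{a+1}).$$
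By exactness, $\alpha_*:B(m)_{2m}S^a\to B(m)_{2m}U_m$ is zero. The class of $\alpha$ in $\pi_aU_m=\operatorname{Hom}(B(m)_{2m}S^a,\mathbb Q/R)$ is the composite of $\alpha_*$ with the tautological homomorphism $B(m)_{2m}U_m\to\mathbb Q/R$. So $\alpha=0$. ∎

**Corollary 4.4.** Every class in $H^{2m+1}(U_m;R)$ has the form $\tilde\beta c+\omega$. Here $c\in H^{2m}U_m$, and $\omega$ is a linear combination of nonempty products of classes $\tilde\beta\mathcal P^lb$ with $l\ge1$, $|b|$ even, and $0<|b|\le2\lfloor m/p\rfloor$.

*Proof.* The group is a finite $p$-group. So it is generated by any set of classes whose reductions span the image of reduction mod $p$. That image has a filtration whose quotients are the groups $\operatorname{im}\beta_r\subset E_r$.

The classes $\tilde\beta c$ account for $r=1$. For $r\ge2$, (F5) and the Leibniz rule show that $\operatorname{im}\beta_r$ is spanned by products of classes $\beta_r(b^{p^{r-1}})$, where each $b$ is a monomial of positive even degree. Such a class is represented by the reduction of $\tilde\beta\mathcal P^{r-1}b$.

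Finally, each factor has degree $p^l|b|+1\le2m+1$, which gives the bound on $|b|$. ∎

A map $\theta:\Sigma^{2m-a}B(i)\to B(m)$ induces a map $U_m\to Y_{a+1}(B(i))$. We write $\theta^\sharp$ for the resulting pullback in cohomology.

**Lemma 4.5.** Let $a\in\{2i-1,2i\}$. There is a class $c\in H^aY_{a+1}(B(i))$ such that, for every $m$, each class in $H^aU_m$ is congruent modulo decomposables to some $\theta^\sharp c$. If $a=2i$, then any $c\in H^{2i}U_i$ that is nonzero on $\pi_{2i}U_i$ has this property.

*Proof.* Let $E$ have finite homotopy groups. We claim that there is a natural injection
$$P_aH_*(\Omega_0^\infty E)\to B(i)_aE.$$
For $a=2i$ this is (F1). For $a=2i-1$, use the composite
$$P_{2i-1}H_*(\Omega_0^\infty E)\to P_{2i}H_*(\Omega^\infty\Sigma\tau_{\ge1}E)\to[T_i,\Sigma\tau_{\ge1}E]\to[T_i,\Sigma E].$$
The first two maps are injective by (F4) and (F1). The third is injective because $[T_i,\tau_{\le0}E]=0$.

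Dualizing gives a natural surjection $[E,\Sigma^aIB(i)]\to Q^aH^*(\Omega_0^\infty E)$. By Yoneda's lemma it is given by pulling back a single class $c$. Now take $E=\Sigma^{2m}IB(m)$. Since $I$ is a duality on spectra with finite homotopy groups, every map $E\to\Sigma^aIB(i)$ is dual to some $\theta$.

Suppose $c'\in H^{2i}U_i$ is nonzero on $\pi_{2i}$. Write $c'\equiv\theta^\sharp c$ modulo decomposables, with $\theta$ a self-map of $B(i)$. Then $\theta$ is nonzero on $\pi_0$, so it is an equivalence. Hence $c'$ has the same property as $c$. ∎

## 5. The $v_1$-towers

For a finite spectrum $X$, the $E_2$-term of the Adams spectral sequence for $BP_*X$ is
$$\mathcal E(X)=H\Big(H_*X\otimes\mathbb F_p[v_0,v_1,\dots],\ \sum_r v_rQ_r\Big).$$
Here $v_r$ has stem $2p^r-2$ and filtration $1$. The spectral sequence is a module over the collapsing spectral sequence for $BP_*$.

Let $\mathcal L(X)$ be the analogous homology formed with $v_0$ and $v_1$ only. Filtering by polynomial degree in the remaining variables gives an algebraic spectral sequence
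$$\mathcal L(X)\otimes\mathbb F_p[v_2,v_3,\dots]\Longrightarrow\mathcal E(X), \tag{5.1}$$
which is finite in each bidegree.

Free $\Lambda[Q_0,Q_1]$-summands of $H_*X$ contribute to $\mathcal L(X)$ only in filtration zero. A monomial $v^J$ in $v_2,v_3,\dots$ satisfies
$$\operatorname{filt}(v^J)\le\frac{|v^J|}{(p+1)q}=\frac{|v^J|}{2(p^2-1)}. \tag{5.2}$$

**Lemma 5.1.** Let $N=\nu(m-1)$. There is a map $\varphi_m:C_m\to BP$ of Adams filtration $N$ that is $p^N$ times a unit on $\pi_0$. It is detected by a class of $\mathcal E(DC_m)$ whose image is nonzero when all $v_r$ other than $v_1$ are set to zero.

*Proof.* The module $H_*DC_m$ has one $Q_0$-homology class, in degree $0$, and one $Q_1$-homology class, in degree $-qN$. By (F6) it is the sum of a free module and one zigzag. These two degrees determine the zigzag. It has basis $a_0,\dots,a_N,b_1,\dots,b_N$, with
$$|a_t|=-qt,\qquad Q_0a_t=b_t=Q_1a_{t-1}\quad(1\le t\le N).$$
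The element
$$z=\sum_{t=0}^N(-1)^tv_0^{N-t}v_1^ta_t$$
is a cycle of stem $0$ and filtration $N$.

The odd part of the zigzag's contribution to $\mathcal L$ is generated by the $b_t$, with relations
$$v_1b_1=0,\qquad v_0b_t=-v_1b_{t+1},\qquad v_0b_N=0.$$
It is therefore spanned by the classes $v_0^sb_t$ with $0\le s\le N-t$.

Consider stem $-1$ on the left of (5.1).

- A class $v^Jv_0^sb_t$ has $|v^J|=qt$. Its filtration is at most $N-t+t/(p+1)<N$.
- Put $k'=\lfloor(m-1)/p\rfloor$. The module $H_*DC_m$ lies in degrees at least $-2pk'$. So a class coming from a free summand has filtration at most $pk'/(p^2-1)\le k'\le N$.

Thus stem $-1$ is zero above filtration $N$. It follows that $z$ lifts to a class $\hat z\in\mathcal E(DC_m)$, and that $\hat z$ is a permanent cycle in the Adams spectral sequence. Choose $\varphi_m\in BP_0(DC_m)$ representing it. This is possible because that group is dense in its $p$-completion.

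Setting all $v_r$ but $v_0$ to zero sends $\hat z$ to $v_0^Na_0$. Comparison along $BP\to HR$ then gives the assertion about $\pi_0$. Setting all $v_r$ but $v_1$ to zero sends $\hat z$ to $\pm v_1^Na_N\ne0$. ∎

Define
$$\gamma_m=\varphi_m\partial\in[\Sigma^{-1}B(m),BP]=BP_{2m-1}T_m.$$
It has Adams filtration at least $\nu(m-1)$. In that filtration it is represented by the image $\hat\gamma_m\in\mathcal E(T_m)$ of $\hat z$.

**Lemma 5.2.** Suppose $k=\lfloor m/p\rfloor\ge3$, and let $1\le i\le k$ and $N=\nu(m-1)$.

1. Every element of $BP_{2m}T_i$ of Adams filtration at least $N$ is zero.
2. Every element of $BP_{2m-1}T_i$ of Adams filtration at least $N$ equals $\lambda\gamma_i$ for some $\lambda\in BP_{2m-2i}$.

*Proof.* **Step 1: the towers.** The module $H_*T_i$ has no $Q_0$-homology. Its $Q_1$-homology has one class in degree $2i-q\nu(i)$ and one in degree $2i-1-q\nu(i-1)$. So it is the sum of a free module and one zigzag with basis $x_0,g_0,\dots,x_j,g_j$, where
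$$Q_0x_t=g_t\quad(0\le t\le j),\qquad Q_1x_t=g_{t-1}\quad(1\le t\le j).$$
The $Q_1$-homology classes are $x_0$ and $g_j$.

In the dual module $M(i)$, the even class has the representative $\mu_i$, which is killed by $Q_0$. It is therefore dual to $x_0$ and not to $g_j$. Hence
$$|x_0|=2i-q\nu(i),\qquad j=\nu(i)-\nu(i-1).$$

The zigzag contributes to $\mathcal L(T_i)$ the basis $\{v_1^sg_t\}$, with $v_0g_t=-v_1g_{t-1}$ and $v_0g_0=0$. Put $\bar\gamma=v_1^{\nu(i-1)}g_j$. The class $v_1^sg_t$ has stem $2i-1+qr$, where $r=s+t-\nu(i)$. If $r\ge0$, then
$$v_1^sg_t=\pm v_0^{j-t}v_1^r\bar\gamma. \tag{5.3}$$

**Step 2: $\hat\gamma_i$ maps to a nonzero scalar multiple of $\bar\gamma$.** The class $\bar\gamma$ spans $\mathcal L(T_i)$ in stem $2i-1$ and filtration $\nu(i-1)$. This is clear if $\nu(i-1)>0$. Otherwise $i\le p$, and then $\dim M(i)=2j+2$, so there are no free summands.

The three terms of (2.1) have $Q_1$-homology of dimensions $1,2,1$. Hence $\partial$ is onto on $Q_1$-homology, and its dual is injective. By the last assertion of Lemma 5.1, the image of $\hat\gamma_i$ in $\mathcal L(T_i)$ is nonzero.

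**Step 3: all other classes lie below filtration $N$.** We examine the left side of (5.1) in stems $2m-1$ and $2m$. Note that
$$N=k-1+\nu(k-1)\ \text{ if }m=pk,\qquad N=k+\nu(k)\ \text{ if }p\nmid m.$$

Since $T_i$ has cells in positive dimensions, a class coming from a free summand has filtration less than $m/(p^2-1)$. If $m=pk$, this bound is at most $2k/3\le k-1\le N$. If $p\nmid m$, it is less than $2(k+1)/3\le k\le N$.

Now take a class $v^Jv_1^sg_t$ with $r\le-1$. Its stem is odd, so it is $2m-1$, and $|v^J|=2m-2i-qr$. Since $s\le\nu(i)+r$, its filtration is at most
$$\nu(i)+r+\frac{2m-2i-qr}{(p+1)q}\ \le\ \nu(i)-1+\frac{m-i+p-1}{p^2-1}. \tag{5.4}$$
The right side is less than $N$ in each of the three possible cases.

- If $p\nmid m$, the last fraction is at most $(pk+2p-3)/(p^2-1)<k+1$, and $\nu(i)\le\nu(k)$.
- If $m=pk$ and $i<k$, the fraction is at most $(pk+p-2)/(p^2-1)<k$, and $\nu(i)\le\nu(k-1)$.
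- If $m=pk$ and $i=k$, we need $\operatorname{ord}_p(k)+(k+1)/(p+1)<k$. This holds because $\operatorname{ord}_p(k)\le k/2$ and $(k+1)/3<k/2$.

**Step 4.** In filtrations at least $N$, the left side of (5.1) is therefore zero in stem $2m$. By (5.3), it is spanned by multiples of $\bar\gamma$ in stem $2m-1$. By Step 2, the corresponding statements hold for $\mathcal E(T_i)$ and $\hat\gamma_i$.

Given an element as in (2), we can thus subtract a $BP_*$-multiple of $\gamma_i$ to raise its filtration. The groups $BP_dT_i$ are finite, so their Adams filtrations terminate. Both assertions follow. ∎

## 6. Proof of Theorem A

Put $W_m=Y_{2m}(BP)$. An element $\gamma\in BP_{2m-1}T_i$ is a map $\Sigma^{2m-2i-1}B(i)\to BP$, so it induces a map $W_m\to U_i$. Multiplication by $\lambda\in BP_{2m-2i}$ induces a map $W_m\to W_i$. We write $\gamma^\sharp$ and $\lambda^\sharp$ for the pullbacks in cohomology. Then $(\lambda\gamma_i)^\sharp=\lambda^\sharp\gamma_i^\sharp$.

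**Proposition 6.1.** For every $m\ge1$:

- (a) There is a class $c_m\in H^{2m}U_m$, nonzero on $\pi_{2m}U_m$, such that $\gamma_m^\sharp c_m$ is integral.
- (b) For every connected CW complex $X$, the image of $BP_{2m}X\to H_{2m}(X;R)$ contains $p^{\nu(m-1)}H_{2m}(X;R)$.

*Proof.* We use induction on $m$. Put $k=\lfloor m/p\rfloor<m$ and $N=\nu(m-1)$.

**Step 1: $\gamma_m^\sharp$ sends every class of even degree at most $2k$ to an integral class.**

Suppose first that $k\le2$. By (3.1), the homotopy groups of $W_m$ are free and lie in even degrees. Its fourth Postnikov section is $K(\pi_2,2)\times K(\pi_4,4)$, because $H^5(K(\pi_2,2);\pi_4)=0$. So $H_2(W_m;R)$ and $H_4(W_m;R)$ are free. Hence every mod $p$ class of degree $2$ or $4$ is integral.

Now suppose $k\ge3$. We show by induction on $a\le2k$ that $\gamma_m^\sharp u$, for $u\in H^aU_m$, is integral if $a$ is even and zero if $a$ is odd. For decomposable $u$ this follows from the cases of lower degree. By Lemma 4.5 we may therefore assume $u=\theta^\sharp c$, where $a\in\{2i-1,2i\}$ and $i\le k$. If $a=2i$, we may take $c=c_i$.

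The composite
$$\gamma'=\gamma_m\circ\Sigma^{-1}\theta\in BP_{2m-1+2i-a}T_i$$
has Adams filtration at least $N$. If $a$ is odd, then $\gamma'=0$ by Lemma 5.2(1), so $\gamma_m^\sharp u=0$. If $a$ is even, then $\gamma'=\lambda\gamma_i$ by Lemma 5.2(2). In that case
$$\gamma_m^\sharp u=\lambda^\sharp\gamma_i^\sharp c_i,$$
which is integral by (a) for $i$.

**Step 2: a null composite.**

Let $Z$ be the homotopy pullback of $BP\to HR\xleftarrow{\,p^N}HR$. It is connective with $\pi_0Z=R$. The map $Z\to BP$ is multiplication by $p^N$ on $\pi_0$ and an isomorphism on higher homotopy groups. By Lemma 5.1, $\varphi_m$ lifts to a map $C_m\to Z$ that is an isomorphism on $\pi_0$.

Put $W'=Y_{2m}(Z)$. Dualizing these maps and (4.2) gives
$$W_m\to W'\to Y_{2m}(C_m)\to U_m\to Y_{2m+1}(B_1(k)). \tag{6.1}$$
The composite of the last two maps is null. Let $f:W'\to U_m$ be the composite of the middle two.

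The map $f$ is onto on $\pi_{2m}$. Indeed, $W'\to Y_{2m}(C_m)$ is an isomorphism on $\pi_{2m}$, and $\pi_{2m}Y_{2m+1}(B_1(k))=0$ by (3.1).

The map $W_m\to W'$ is an isomorphism on homotopy groups below degree $2m$. So it is injective on $H^a(-;R)$ for $a\le2m-1$. Since $2k+1\le2m-1$, Step 1 gives:

$$f^*b\text{ is integral for every }b\in H^*U_m\text{ of even degree at most }2k. \tag{6.2}$$

We have $2m+1\le2p(k+1)-1$. By (F3) and the converse part of Lemma 3.1, there is a class in $H^{2m+1}(Y_{2m+1}(B_1(k));R)$ with unit value on the top homotopy group. Let $\eta\in H^{2m+1}(U_m;R)$ be its pullback. The null composite gives
$$f^*\eta=0. \tag{6.3}$$

The map $\rho$ lies over the reduction map $HR\to H\mathbb F_p$, whose Anderson dual is the Bockstein. So on the top cover $K(\mathbb F_p,2m)\to U_m$, the class $\eta$ restricts to a unit multiple of $\tilde\beta\iota$. In particular this restriction is nonzero.

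**Step 3: the higher Bocksteins force the first.**

Write $\eta=\tilde\beta c+\omega$ as in Corollary 4.4. The classes $b$ occurring in $\omega$ have degree strictly between $0$ and $2m$. So $\omega$ restricts to zero on $K(\mathbb F_p,2m)$. Hence $c$ restricts nontrivially, which means that $c$ is nonzero on $\pi_{2m}U_m$.

By (6.2) and (F5), every factor $\tilde\beta\mathcal P^lb$ in $\omega$ pulls back to zero on $W'$. Thus $f^*\omega=0$, and (6.3) forces
$$\tilde\beta f^*c=0.$$
So $f^*c$ is integral. Pulling back to $W_m$ proves (a) with $c_m=c$.

Since $f$ is onto on $\pi_{2m}$, an integral lift of $f^*c$ takes a unit value on a generator of $\pi_{2m}W'$. By Lemma 3.1, $Z_{2m}X\to H_{2m}(X;R)$ is onto for every connected $X$. By the definition of $Z$, this proves (b). ∎

*Proof of Theorem A.* Every homology class is carried by a finite complex, and we may treat its components separately. So let $X$ be a finite connected complex.

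The spectrum $BP$ is a summand of $MU_{(p)}$, compatibly with the Thom maps. Proposition 6.1(b), applied at every prime, shows that $(m-1)!$ annihilates the cokernel of $MU_{2m}X\to H_{2m}(X;\mathbb Z)$. Applying this to $\Sigma X$ gives the same multiplier in dimension $2m-1$.

Thus $k_U(n)$ divides $\lfloor(n-1)/2\rfloor!$. The reverse divisibility is Rozhdestvenskii's bound (1.1). Taking odd parts gives $k_{SO}(n)$. ∎

## 7. Proof of Theorem B

Let $X$ be a finite $2d$-skeleton of $K(\mathbb Z/n,2)$, let $\alpha$ generate $H^3(X;\mathbb Z)=\mathbb Z/n$, and put $r=d-1$. As in [DW], we test against projective space. Let $x$ generate $H^2(\mathbb{CP}^r;\mathbb Z)$, and let $g:\mathbb{CP}^r\to X$ classify its reduction mod $n$.

Suppose $P$ is a principal $PU_N$-bundle on $X$ with class $\alpha$. Let $w\in H^2(X;\mathbb Z/N)$ be the obstruction to lifting $P$ to $SU_N$. Its integral Bockstein is $\pm\alpha$. Since $H^2(X;\mathbb Z)=0$, the class $w$ has order exactly $n$. As a homomorphism $\mathbb Z/n\to\mathbb Z/N$, it therefore sends $1$ to $Nu/n$ for some $u$ prime to $n$.

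Since $H^3(\mathbb{CP}^r;\mathbb Z)=0$, the bundle $g^*P$ is the projectivization of a vector bundle $E$ of rank $N$. We have $c_1(E)\equiv\pm g^*w\pmod N$. Hence
$$c_1(E)/N=(b/n)\,x\qquad\text{for some integer }b\text{ prime to }n.$$

The class $\operatorname{ch}(E)e^{-c_1(E)/N}$ is invariant under simultaneous translation of the Chern roots. So it is a rational characteristic class of the projective bundle, and it is pulled back from $X$. But $H^j(X;\mathbb Q)=0$ for $0<j\le2r$. So this class equals $N$. With $t=e^x-1$, we obtain
$$\operatorname{ch}(E)=Ne^{bx/n}=N(1+t)^{b/n}. \tag{7.1}$$

The Chern character identifies $K^0(\mathbb{CP}^r)$ with $\mathbb Z[t]/(t^{r+1})$. The coefficient of $t^r$ in (7.1) is therefore an integer:
$$N\cdot\frac{b(b-n)\cdots(b-(r-1)n)}{n^r\,r!}\in\mathbb Z.$$
Each factor $b-jn$ is prime to $n$. So for every prime $p\mid n$,
$$\operatorname{ord}_pN\ge r\operatorname{ord}_pn+\operatorname{ord}_p(r!).$$
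The right side of (1.2) thus divides every such $N$, and so it divides $\operatorname{ind}(\alpha)$. With (1.2), this proves Theorem B. ∎

**The differentials.** Consider the twisted $K$-theory Atiyah–Hirzebruch spectral sequence of $(X,\alpha)$. By [AW2], the index is the product of the orders of the images of the differentials $d_{2j+1}$ on $E^{0,0}$, for $1\le j\le d-1$. Also by [AW2], the $j$th order divides $\prod_{p\mid n}p^{\operatorname{ord}_p(nj)}$. The single condition in top degree therefore forces every one of these differentials to have exactly that order.

**The case $n=d=4$.** Theorem B gives index $128$, whereas [Gu2, Theorem 1.3] states $64$. Here is a check using only Chern classes. If the index were $64$, there would be a bundle as above with $N=64h$ and $h$ odd. By (7.1), its total Chern class on $\mathbb{CP}^3$ would be
$$(1+bx/4)^{64h}=(1+16b\,x+126b^2x^2+651b^3x^3)^h$$
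with $b$ odd. Then $c_1c_2$ is even and $c_3$ is odd. This violates the Schwarzenberger congruence $c_3\equiv c_1c_2\pmod2$, which holds for every complex vector bundle on $\mathbb{CP}^3$. I have not identified the step in [Gu2] responsible for the discrepancy.
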